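\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\meo}{meo}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\wr}{\mathop{\mathrm{wr}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\def\cent#1#2{{\bf C}_{#1}(#2)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Primitive groups without the Classification]{On the minimal degree, element orders and order of primitive permutation groups, without the classification of finite simple groups}
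\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, without the classification of finite simple groups, that a primitive permutation group of degree $n$ which is not a Cameron group has minimal degree linear in $n$, element orders $O(n^3)$, and order $\exp(O((\log n)^3))$. The strongest previous classification-free bound on the order was $\exp(n^{1/3+o(1)})$. The main step is a direct characterisation of the alternating groups: a sufficiently large non-abelian simple group is alternating if, in some non-trivial transitive action, a non-identity element fixes at least two thirds of the points.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

In 1871, Camille Jordan~\cite{Jordan} proved that a primitive permutation group containing a non-identity element that moves only a bounded number of points is alternating or symmetric, or has bounded degree. Since then it has been a guiding principle that primitive groups are small unless they are built from alternating groups in an obvious way. They should have few elements, and each non-identity element should have small order and move many points.

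All groups in this paper are finite. For a permutation group $G$ of degree $n\geq2$, the \emph{minimal degree} $\mu(G)$ is the least number of points moved by a non-identity element, and $\meo(G)$ is the largest order of an element. The \emph{base size} $b(G)$ is the least size of a set of points with trivial pointwise stabilizer, so that $|G|\leq n^{b(G)}$. A primitive group $G$ is a \emph{Cameron group} if
\[\Alt(m)^\ell\unlhd G\leq\Sym(m)\wr\Sym(\ell),\]
acting on the $\ell$-tuples of $k$-subsets of $\{1,\ldots,m\}$, where $m\geq5$, $\ell\geq1$ and $1\leq k<m/2$.

With the classification of finite simple groups (CFSG) the principle is known in a sharp form. Let $G$ be primitive and not a Cameron group. Then $|G|\leq n^{O(\log n)}$ by Cameron~\cite{Cameron} (see also~\cite{Maroti}), and $\mu(G)\geq n/3$ by Liebeck and Saxl~\cite{LS}. Guest, Morris, Praeger and Spiga~\cite{GMPS} described the groups with $\meo(G)\geq n/4$, and Guest and Spiga~\cite{GS} showed that $\meo(G)\leq n$. These proofs go through the simple groups family by family, and so they do not explain why the alternating groups are the only source of large examples. Here we solve the following problem.
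\begin{center}
\emph{Show, without CFSG, that a primitive group other than a Cameron group has\\ linear minimal degree, polynomial element orders and quasipolynomial order.}
\end{center}

This problem has a long history. For doubly transitive groups not containing $\Alt(n)$, Bochert~\cite{Bochert} proved that $\mu(G)\geq n/4-1$, and Pyber~\cite{Pyber}, building on work of Babai~\cite{Babai82}, proved that $|G|\leq\exp(O((\log n)^3))$. For general primitive groups not containing $\Alt(n)$, Praeger and Saxl~\cite{PS} obtained $|G|\leq 4^n$. Babai~\cite{Babai81,Babai82} improved this to $\exp(O(n^{1/2}(\log n)^2))$ and gave a lower bound of order $n^{1/2}$ for $\mu(G)$. In 2015, Sun and Wilmes~\cite{SW} reached $\exp(O(n^{1/3}(\log n)^{7/3}))$ outside three families of Cameron groups, and to our knowledge this has remained the best bound. Linear lower bounds for $\mu(G)$ were obtained in rank $3$ by Babai~\cite{BabaiSRG} and in rank $4$ by Kivva~\cite{Kivva}. The wish for a classification-free proof of Cameron's theorem, even with the threshold $\exp(n^\epsilon)$, is one of the main motivations for Babai's conjectures on primitive coherent configurations; see~\cite[Section~1.2]{SW} and~\cite[Sections~1.2 and~1.3]{Eberhard}.

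Our main result is Theorem~\ref{main}. \emph{No proof in this paper depends on CFSG}, on the Schreier conjecture, or on the Odd Order Theorem.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that, if $G$ is a primitive permutation group of degree $n$ which is not a Cameron group, then
\begin{enumerate}
\item $\mu(G)\geq n/c$;
\item $\meo(G)<n^3$, with finitely many exceptions;
\item $b(G)\leq c(\log n)^2$, and hence $|G|\leq\exp(c(\log n)^3)$.
\end{enumerate}
\end{theorem}

The heart of the matter is a statement about simple groups. Its second part is a classification-free form of Gluck's uniform bound on character ratios~\cite{Gluck}.

\begin{theorem}\label{simple}
The following holds for all but finitely many non-abelian simple groups $T$ that are not alternating. If $T\leq G\leq\Aut(T)$ and $1\neq g\in G$, then
\begin{enumerate}
\item $g$ moves more than one third of the points in every faithful transitive action of $G$;
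\item $|\chi(g)|<\frac{23}{24}\chi(1)$ for every faithful irreducible complex character $\chi$ of $G$.
\end{enumerate}
\end{theorem}

From this we recover the constant $1/3$ of Liebeck and Saxl, up to finitely many possibilities for the simple factor of the socle.

\begin{theorem}\label{third}
Let $G$ be a primitive permutation group of degree $n$ with $\mu(G)\leq n/3$. Then either
\begin{enumerate}
\item $G$ is a Cameron group; or
\item $G\leq H\wr\Sym(\ell)$ in product action, where $\ell\geq1$ and $H$ belongs to a fixed finite list of almost simple primitive groups.
\end{enumerate}
\end{theorem}

\begin{remark}
As explained above, stronger bounds follow from CFSG, and what is new here is the independence from it. Theorem~\ref{main}(1) has the correct order of magnitude. In~(2) the correct exponent is $1$. In~(3) we match Pyber's bound for doubly transitive groups, but we lose a factor $\log n$ in the exponent compared with Cameron's theorem. We make no attempt to estimate $c$ or the number of exceptions.
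\end{remark}

\subsection{Comments on the proofs}
Bochert's argument rests on the fact that two permutations whose supports have small intersection have a commutator of small support. Double transitivity is used to find two such permutations that do not commute. We replace it by minimising the proportion $\eps$ of points moved by an element $g$ over \emph{all} actions of a given simple group. One of the competing actions is the action on the conjugacy class of $g$. Hence at least a proportion $\eps$ of the conjugates of $g$ fail to commute with $g$, and each of these shares at least a third of its support with $g$.

If $\eps$ is bounded away from $1/3$ from below, this is far more overlap than random sets would have. A trace computation converts the excess into a real representation in which $g-1$ has bounded rank. From that representation we construct a permutation action in which $g$ moves boundedly many points, and Jordan's theorem identifies the group.

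For the order we follow Babai~\cite{Babai82} and Pyber~\cite{Pyber} in building a base from random translates of one small set. Here Theorem~\ref{simple}(2) takes the place of double transitivity.

Beyond elementary group theory and character theory we quote three results, all proved without CFSG in~\cite{DM}. They are stated below as Theorems~\ref{jordan}, \ref{ONS} and~\ref{smallindex}.

\subsection{Structure of the paper}
In Section~\ref{sec:support} we pass from elements of small support to linear representations. In Section~\ref{sec:linear} we recognise the alternating groups from these representations and we bound character ratios. Theorems~\ref{simple} and~\ref{third} are proved in Sections~\ref{sec:simple} and~\ref{sec:third}. We deduce Theorem~\ref{main} in Section~\ref{sec:main}.

\section{Elements of small support in almost simple groups}\label{sec:support}

Groups act on the right, $[g,h]=g^{-1}h^{-1}gh$, and $\supp(g)$ is the set of points moved by $g$. We write $\E$ for the average over a finite set. We start with two classical facts.

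\begin{theorem}[{Jordan; see~\cite[Section~3.3]{DM}}]\label{jordan}
For each $s$, only finitely many primitive groups $G\leq\Sym(n)$ satisfy $\Alt(n)\not\leq G$ and $\mu(G)\leq s$.
\end{theorem}

\begin{lemma}[Bochert]\label{bochert}
Let $g,h$ be permutations and let $I=\supp(g)\cap\supp(h)$. Then $\supp([g,h])\subseteq I\cup I^g\cup I^h$.
\end{lemma}
\begin{proof}
Let $\alpha\notin I\cup I^g\cup I^h$. If $g$ moves $\alpha$, then $h$ fixes $\alpha$ and $\alpha^{g^{-1}}$. If $h$ moves $\alpha$, then $g$ fixes $\alpha$ and $\alpha^{h^{-1}}$. In both cases, and also when neither moves $\alpha$, the commutator fixes $\alpha$.
\end{proof}

\begin{notation}\label{pairs}
Let $T$ be a non-abelian simple group, identified with its group of inner automorphisms. A \emph{pair} for $T$ consists of an element $1\neq g\in\Aut(T)$ and a set $\Omega$ with $|\Omega|>1$ on which $G=\langle T,g\rangle$ acts, with $T$ transitive. The action is faithful, because every non-trivial normal subgroup of $G$ contains $T$. Given a pair $(g,\Omega)$, we write
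\[C=g^G=g^T,\qquad S_h=\supp_\Omega(h),\qquad n=|\Omega|,\qquad s=|S_g|,\qquad \eps=s/n.\]
For $a,h\in C$ put $t(a,h)=|S_a\cap S_h|/s$, and let $N(h)$ be the set of elements of $C$ that do not commute with $h$. Each point lies in $S_h$ for exactly $\eps|C|$ elements $h\in C$, and so $\E_{h\in C}\,t(g,h)=\eps$.

Finally, let $\eps(T)>0$ be the minimum of $\eps$ over all pairs for $T$.
\end{notation}

\begin{lemma}\label{allactions}
Let $T\leq G\leq\Aut(T)$, and let $G$ act on a set $\Omega$ on which $T$ has no fixed point. Then every $1\neq g\in G$ moves at least $\eps(T)|\Omega|$ points. In particular, $g$ fails to commute with at least $\eps(T)|g^G|$ of its conjugates.
\end{lemma}
\begin{proof}
If $O$ is a $T$-orbit, then either $g$ moves every point of $O$, or $O^g=O$ and $(g,O)$ is a pair. For the last assertion take $\Omega=g^G$ and note that $\cent GT=1$.
\end{proof}

\begin{proposition}\label{spectral}
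Let $(g,\Omega)$ be a pair as in Notation~$\ref{pairs}$ and let $r$ be a positive integer. Suppose that
\[\E_{h\in C}\,(t(g,h)-\eps)^2\geq\eps/r.\]
Then $G$ has a faithful irreducible real representation in which $\rank(g-1)\leq r$.
\end{proposition}
\begin{proof}
Let $B$ be the real $\Omega\times\Omega$ matrix with entries
\[B_{\alpha\beta}=\frac{|\{h\in C\mid\alpha,\beta\in S_h\}|}{\eps s|C|}.\]
It is a positive multiple of a Gram matrix, so it is positive semidefinite. It commutes with $G$ and its row sums are $1$. Moreover
\[\tr B=\frac1\eps,\qquad \tr B^2=\frac{1}{(\eps s|C|)^2}\sum_{a,h\in C}|S_a\cap S_h|^2=\frac{\E_{h\in C}\,t(g,h)^2}{\eps^2}.\]
Let $B_0$ be the restriction of $B$ to the space $W$ of vectors in $\R^\Omega$ with coordinate sum zero. Then
\[\tr B_0<\frac1\eps,\qquad\tr B_0^2=\frac{\E_{h\in C}\,(t(g,h)-\eps)^2}{\eps^2}\geq\frac1{r\eps}.\]
The largest eigenvalue $\lambda$ of $B_0$ satisfies $\tr B_0^2\leq\lambda\tr B_0$, and so $\lambda\geq1/r$. Let $V$ be an irreducible $\R G$-submodule of the $\lambda$-eigenspace of $B_0$. Its dimension $d$ satisfies $d\leq(\tr B_0)/\lambda\leq r/\eps$. Since $T$ is transitive, it fixes no non-zero vector of $W$, and hence $V$ is faithful.

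The orthogonal projection $\Pi$ of $\R^\Omega$ onto $V$ commutes with the transitive group $G$, so all its diagonal entries equal $d/n$. The space $U=V(g-1)$ lies both in $V$ and in the space $\R^{S_g}$ of vectors supported on $S_g$. Extend an orthonormal basis of $U$ to an orthonormal basis $e_1,\ldots,e_s$ of $\R^{S_g}$. Then
\[\dim U\leq\sum_{i=1}^s\langle e_i\Pi,e_i\rangle=\sum_{\alpha\in S_g}\Pi_{\alpha\alpha}=\eps d\leq r.\qedhere\]
\end{proof}

\section{Linear representations of almost simple groups}\label{sec:linear}

For a matrix $X$ we write $X^*$ for the conjugate transpose, $\|X\|_{\mathrm{op}}$ for the operator norm, and $\|X\|=(\tr XX^*)^{1/2}\geq\|X\|_{\mathrm{op}}$. The first lemma is the Bieberbach--Frobenius argument from the standard proof of Jordan's theorem on linear groups (see~\cite[\S36]{CR}).

\begin{lemma}\label{frobenius}
If $G$ is an almost simple group of unitary matrices, then $\|x-1\|_{\mathrm{op}}\geq1/2$ for all $1\neq x\in G$.
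\end{lemma}
\begin{proof}
Let $Z=\{x\in G\mid\|x-1\|_{\mathrm{op}}<1/2\}$. This is a union of conjugacy classes, and $G$ has no non-trivial abelian normal subgroup. So it suffices to show that the elements of $Z$ commute.

Suppose that $a,b\in Z$ do not commute and, given $a$, choose $b$ with $\|b-1\|_{\mathrm{op}}$ minimal. We have
\[\|[a,b]-1\|_{\mathrm{op}}=\|(a-1)(b-1)-(b-1)(a-1)\|_{\mathrm{op}}<\|b-1\|_{\mathrm{op}},\]
so $a$ commutes with $[a,b]$ and hence with $a^b$. As $a\neq a^b$, these two matrices have a common complex eigenvector $v$ with different eigenvalues. Then $v$ and $vb^{-1}$ lie in different eigenspaces of $a$, so they are orthogonal. This gives $\|b-1\|_{\mathrm{op}}\geq\sqrt2$, a contradiction.
\end{proof}

With CFSG, results of the following kind are well known; compare~\cite{Hall}. Step~3 of our proof is modelled on the construction of good sets in stable graphs by Malliaris and Shelah~\cite{MS}, and Step~2 is a variant of the margin argument for the perceptron algorithm. The example to keep in mind is the class $C$ of transpositions in $\Sym(m)$. There the set $P$ of Step~4 should be thought of as the set of transpositions moving a given letter.

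\begin{proposition}\label{boundedrank}
Let $r$ be a positive integer. Let $T$ be a non-abelian simple group, $1\neq g\in\Aut(T)$ and $G=\langle T,g\rangle$. Suppose that $G$ has a faithful irreducible real representation in which $\rank(g-1)\leq r$. Then $T$ is alternating, or $|T|$ is bounded in terms of $r$.
\end{proposition}
\begin{proof}
We may assume that $G$ consists of orthogonal $d\times d$ matrices. By Lemma~\ref{frobenius} and the compactness of the orthogonal group, $|G|$ is bounded in terms of $d$. So we may assume that $d>512r^2$.

Define $C$ and $N(h)$ as in Notation~\ref{pairs}. Put $D=|N(g)|$, which is positive by Lemma~\ref{allactions}. For $a\in C$ let $X_a=a-1$. Then $X_aX_a^*=X_a^*X_a$ and $\|X_a\|^2\leq4r$. For $a,h\in C$ put
\[F(a,h)=\|[a,h]-1\|^2=\|X_aX_h-X_hX_a\|^2.\]
By Lemma~\ref{frobenius},
\begin{equation}\label{gap}
F(a,h)=0\ \text{ if }a\notin N(h),\qquad F(a,h)\geq1/4\ \text{ if }a\in N(h).
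\end{equation}

\smallskip\noindent\textsc{Step 1: $D\leq|C|/2$.}
The matrix $\E_{h\in C}X_hX_h^*$ is symmetric and commutes with $G$. By irreducibility it is a scalar, and this scalar is at most $4r/d$. Hence $\|X_gX_h\|^2$ and $\|X_hX_g\|^2$ both have average at most $16r^2/d$. Thus $\E_{h\in C}F(g,h)\leq64r^2/d<1/8$, and the claim follows from~\eqref{gap}.

\smallskip\noindent\textsc{Step 2: splitting a set decreases its radius.}
With $X=X_a$ and $Y=X_h$ we have
\[F(a,h)=2\sum_{i,j}(X^*X)_{ij}(Y^*Y)_{ij}-2\sum_{i,j,k,l}X_{ij}X_{lk}Y_{jk}Y_{il}.\]
So $F(a,h)=\langle u_a,w_h\rangle$ in $\R^{d^2+d^4}$, where $u_a$ has coordinates $(X^*X)_{ij}$ and $X_{ij}X_{lk}$, and $w_h$ has coordinates $2(Y^*Y)_{ij}$ and $-2Y_{jk}Y_{il}$. Since $\|u_a\|^2\leq2\|X\|^4$, we have $\|u_a\|\leq6r$. Similarly $\|w_h\|\leq12r$.

For $\emptyset\neq A\subseteq C$, let $\rho(A)$ be the least radius of a closed ball containing $\{u_a\mid a\in A\}$. Put $\gamma=1/(96r)$. We claim that, if $h\in C$ and both $A_0=A\setminus N(h)$ and $A_1=A\cap N(h)$ are non-empty, then
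\begin{equation}\label{radius}
\min\{\rho(A_0)^2,\rho(A_1)^2\}\leq\rho(A)^2-\gamma^2.
\end{equation}
Let $z$ be the centre of a smallest ball for $A$ and let $e=w_h/\|w_h\|$. By~\eqref{gap}, $\langle u_a,e\rangle$ is zero on $A_0$ and at least $2\gamma$ on $A_1$. If $\langle z,e\rangle\leq\gamma$, then for $a\in A_1$ we have $\langle u_a-z,e\rangle\geq\gamma$, and so $\|u_a-z-\gamma e\|^2\leq\rho(A)^2-\gamma^2$. Otherwise the same calculation applies to $A_0$ and $-e$. This proves~\eqref{radius}.

\smallskip\noindent\textsc{Step 3: a large set that cannot be split.}
Define $\delta_0=1$ and $\delta_{i+1}=\delta_i^2/20$. We start at stage $0$ with $A=N(g)$, and at stage $i$ we have a set $A\subseteq N(g)$ with $|A|\geq\delta_iD$. Suppose that, for some $h\in C$, both $A\setminus N(h)$ and $A\cap N(h)$ have size at least $\delta_{i+1}D$. Then we replace $A$ by whichever has the smaller radius and pass to stage $i+1$.

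By~\eqref{radius}, this process stops at a stage $i\leq(6r/\gamma)^2$. Put $\delta=\delta_i$ and $\delta'=\delta^2/20$, so that $1/\delta$ is bounded in terms of $r$. The final set $A$ has $|A|\geq\delta D$ and, for every $h\in C$, exactly one of $|A\setminus N(h)|$ and $|A\cap N(h)|$ is less than $\delta'D$.

\smallskip\noindent\textsc{Step 4: a new action.}
Let
\[P=\{h\in C\mid |A\setminus N(h)|<\delta'D\},\qquad\Delta=\{P^x\mid x\in G\}.\]
Clearly $g\in P$. By Step~1, $\E_{h\in C}|A\cap N(h)|=|A|D/|C|\leq|A|/2$, and so $P\neq C$. As $T$ is transitive on $C$, it does not fix $P$.

Suppose that $P^x\neq P^y$, and choose $h\in P^x\setminus P^y$. Then $|A^x\setminus N(h)|<\delta'D$ and $|A^y\cap N(h)|<\delta'D$, whence
\begin{equation}\label{disjoint}
|A^x\cap A^y|<2\delta'D.
\end{equation}
Now $A^x\setminus N(g)\subseteq A^x\cap A^{xg}$. So, if $g$ moves $P^x$, then~\eqref{disjoint} gives $|A^x\cap N(g)|>(\delta-2\delta')D$.

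Put $q=\lceil2/\delta\rceil$ and note that $q(q+1)\leq12/\delta^2$. Suppose that $g$ moves $q$ distinct elements $P^x$ of $\Delta$. Inclusion--exclusion for the corresponding sets $A^x\cap N(g)$ gives
\[D\geq q(\delta-2\delta')D-q(q-1)\delta'D=(q\delta-q(q+1)\delta')D\geq(2-12/20)D,\]
which is impossible. Thus $g$ moves fewer than $2/\delta$ elements of $\Delta$.

Choose $x\in T$ with $y=[g,x]\neq1$. Then $y\in T$, and $y=g^{-1}g^x$ moves fewer than $4/\delta$ elements of $\Delta$. The simple group $T$ acts faithfully and primitively on a system of maximal proper blocks in the $T$-orbit of $P$, and $y$ moves fewer than $4/\delta$ of these blocks. The proposition now follows from Theorem~\ref{jordan}.
\end{proof}

The averaging in Step~1 also bounds character ratios in terms of $\eps(T)$.

\begin{proposition}\label{characters}
Let $T\leq G\leq\Aut(T)$ with $T$ non-abelian simple, and let $\chi$ be a faithful irreducible complex character of $G$. Then $|\chi(g)|\leq(1-\eps(T)/8)\chi(1)$ for all $1\neq g\in G$.
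\end{proposition}
\begin{proof}
Realise $\chi$ by unitary $d\times d$ matrices and put
\[\nu(x)=\min_{|z|=1}\frac{\|x-z\|^2}{d}=2\left(1-\frac{|\chi(x)|}{d}\right),\]
where $z$ runs over scalars. As $G$ has trivial centre, $\nu(x)>0$ for $x\neq1$. Choose $g\neq1$ with $\nu=\nu(g)$ minimal, and let $z$ attain the minimum for $g$. For $h\in g^G$ put $X_h=h-z$.

By Schur's lemma, $\E_hX_hX_h^*=\E_hX_h^*X_h$ is the scalar $\nu$. So $\|X_gX_h\|^2$ and $\|X_hX_g\|^2$ have average $\nu^2d$, and
\[\E_h\|[g,h]-1\|^2=\E_h\|X_gX_h-X_hX_g\|^2\leq4\nu^2d.\]
If $[g,h]\neq1$, then $\|[g,h]-1\|^2\geq\nu d$ by the choice of $g$. Lemma~\ref{allactions} now gives $\eps(T)\leq4\nu$, as required.
\end{proof}

\section{Proof of Theorem~\ref{simple}}\label{sec:simple}

By Lemma~\ref{allactions} and Proposition~\ref{characters}, both parts of Theorem~\ref{simple} follow from the next result.

\begin{theorem}\label{epsilon}
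We have $\eps(T)>1/3$ for all but finitely many non-abelian simple groups $T$ that are not alternating.
\end{theorem}
\begin{proof}
Suppose that there is a sequence of non-alternating groups $T$ with $|T|\to\infty$ and $\eps(T)\leq1/3$. All asymptotic notation refers to this sequence, and we discard finitely many terms when necessary.

For each $T$ choose a pair $(g,\Omega)$ with $\eps=\eps(T)$, and use Notation~\ref{pairs}. Replacing $g$ by a power, we may assume that its order is a prime $p$. By Lemma~\ref{allactions},
\begin{equation}\label{minimality}
\text{every }1\neq x\in G\text{ moves at least }s\text{ points of }\Omega,\quad\text{and}\quad|N(g)|\geq\eps|C|.
\end{equation}

Propositions~\ref{spectral} and~\ref{boundedrank}, applied for each fixed $r$, show that $\E_{h\in C}(t(g,h)-\eps)^2=o(\eps)$. By conjugation the same holds with any $a\in C$ in place of $g$. By Chebyshev's inequality, there is $\eta=o(1)$ such that, for each $a\in C$, only $o(\eps|C|)$ elements $h\in C$ have $|t(a,h)-\eps|>\eta$. Call $a,h\in C$ \emph{independent} if $|t(a,h)-\eps|\leq\eta$. Using~\eqref{minimality} we obtain:
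\begin{equation}\label{choice}
\text{given at most four elements of $C$, some element of $N(g)$ is independent of each.}
\end{equation}

Let $a,h\in C$ be independent and non-commuting; such elements exist by~\eqref{choice}. Put $I=S_a\cap S_h$, so that $|I|\leq(\eps+\eta)s\leq(1/3+\eta)s$. For $1\leq j<p$, the element $a^j$ has support $S_a$ and does not commute with $h$. Lemma~\ref{bochert} and~\eqref{minimality} give
\[s\leq|I\cup I^{a^j}\cup I^h|\leq3|I|-|I\cap I^{a^j}|.\]
Therefore
\[\eps=1/3+o(1),\qquad|I|=s/3+o(s),\qquad|I\cap I^{a^j}|\leq3\eta s.\]
If $p\geq5$, then the union of the subsets $I,I^a,I^{a^2},I^{a^3}$ of $S_a$ has size $4s/3+o(s)$, which is impossible. So, passing to a subsequence, we may assume that $p=2$ throughout or $p=3$ throughout.

A cycle of $a$ containing two points of $I$ now contains a point of $I\cap I^a$. Hence only $o(s)$ cycles of $a$ contain more than one point of $I$. When $p=3$, the element $a$ has $s/3$ cycles of length $3$, and by counting the points of $I$ we get:
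\begin{equation}\label{onepoint}
\begin{gathered}
\text{if $p=3$ and $a,h$ are independent and do not commute, then all but $o(s)$}\\
\text{of the $3$-cycles of $a$ contain exactly one point of $S_h$.}
\end{gathered}
\end{equation}

Fix $h\in N(g)$ independent of $g$, and from now on let $I=S_g\cap S_h$. Call $\alpha\in I$ \emph{plain} if neither the $g$-cycle nor the $h$-cycle through $\alpha$ contains another point of $I$. By the previous paragraph, applied to $(g,h)$ and to $(h,g)$, there are $s/3+o(s)$ plain points. For $\alpha$ plain, the union $O_\alpha$ of these two cycles is a $\langle g,h\rangle$-orbit of size $2p-1$. Distinct plain points give distinct orbits.

\smallskip\noindent\textsc{Case $p=2$.}
The element $gh$ induces a $3$-cycle on each $O_\alpha$. These orbits account for $s+o(s)$ of the $5s/3+o(s)$ points of $S_g\cup S_h$. So $(gh)^3$ moves at most $2s/3+o(s)$ points, and $(gh)^3=1$ by~\eqref{minimality}. On the other hand $g$ has $s/2>|I|$ cycles of length $2$, so one of them is fixed pointwise by $h$. On this cycle $(gh)^3$ acts non-trivially, a contradiction.

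\smallskip\noindent\textsc{Case $p=3$.}
On $O_\alpha$ write $g=(\alpha\,\beta\,\gamma)$ and $h=(\alpha\,\delta\,\zeta)$. The four elements
\[a_0=g,\qquad a_1=g^h,\qquad a_2=g^{hg},\qquad a_3=g^{hg^2}\]
of $C$ induce on $O_\alpha$ the cycles $(\alpha\,\beta\,\gamma)$, $(\delta\,\beta\,\gamma)$, $(\delta\,\gamma\,\alpha)$ and $(\delta\,\alpha\,\beta)$. Their supports are the four $3$-subsets of $Q_\alpha=\{\alpha,\beta,\gamma,\delta\}$. For each $i$, as $\alpha$ runs over the plain points, these cycles of $a_i$ cover all but $o(s)$ points of $S_{a_i}$.

By~\eqref{choice}, there is $k\in N(g)$ independent of every $a_i$. By~\eqref{onepoint}, for all but $o(s)$ plain points $\alpha$, the set $S_k$ contains exactly one of $\alpha,\beta,\gamma$. For such $\alpha$, none of the four cycles is contained in $S_k$.

Suppose that $k$ commutes with some $a_i$. Then $S_k$ is $a_i$-invariant, so it is disjoint from the $3$-cycle of $a_i$ in $O_\alpha$ for all these $\alpha$. This gives $t(a_i,k)=o(1)$, whereas independence gives $t(a_i,k)=1/3+o(1)$.

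Thus~\eqref{onepoint} applies to $(a_i,k)$ for all four values of $i$. It follows that, for some plain $\alpha$, every $3$-subset of $Q_\alpha$ contains exactly one point of $S_k$. Summing over the four subsets yields $3|S_k\cap Q_\alpha|=4$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{third}}\label{sec:third}

We need only the following coarse form of the O'Nan--Scott theorem. (The Schreier conjecture enters that theorem only in the finer description of groups with a regular socle, which we do not use.)

\begin{theorem}[{\cite[Theorems~4.1A and~4.6A]{DM}}]\label{ONS}
Let $G$ be a primitive group with no regular normal subgroup. Then $G\leq H\wr\Sym(\ell)$ in product action on $\Delta^\ell$, where $\ell\geq1$, $\soc(G)=\soc(H)^\ell$, and $H$ is a primitive group on $\Delta$ which is almost simple or of diagonal type.
\end{theorem}

Here \emph{diagonal type} means the following. The socle of $H$ is $T^r$ with $T$ non-abelian simple and $r\geq2$, and $\Delta$ is the set of right cosets of $D=\{(t,\ldots,t)\mid t\in T\}$ in $T^r$. The stabilizer of the point $D$ is a subgroup of $\Aut(T)\times\Sym(r)$, acting in the natural way.

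\begin{lemma}\label{regular}
A non-identity permutation $g$ that normalizes a regular subgroup $R$ fixes at most half of the points.
\end{lemma}
\begin{proof}
If $g$ fixes $\omega$, then its fixed points are the points $\omega^x$ with $x\in\cent Rg$, and $\cent Rg\neq R$.
\end{proof}

\subsection{Proof of Theorem~\ref{third} for almost simple groups}

\begin{proposition}\label{AS}
Apart from Cameron groups, only finitely many almost simple primitive groups $G$ of degree $n$ have $\mu(G)\leq n/3$.
\end{proposition}
\begin{proof}
By Theorem~\ref{simple}, we may assume that $G$ is $\Alt(m)$ or $\Sym(m)$ with $m$ large. Let $\Omega$ be the set of size $n$ on which $G$ acts, and call $1,\ldots,m$ \emph{letters}.

Given $1\neq g\in G$, choose a $3$-cycle $y$ with $z=[g,y]\neq1$. Then $z$ is even and moves at most six letters. Since $z=g^{-1}g^y$, we have $|\supp_\Omega(z)|\leq2|\supp_\Omega(g)|$. So it suffices to show that $z$ fixes fewer than $n/3$ points of $\Omega$.

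A point stabilizer $M$ is maximal in $G$ and does not contain $\Alt(m)$. If $M$ is intransitive on the letters, then $G$ is a Cameron group. If $M$ is primitive on the letters, then by Theorem~\ref{jordan} it contains no conjugate of $z$, and $z$ fixes no point of $\Omega$.

Otherwise $\Omega$ is the set of partitions of the letters into parts of size $a$, for some $2\leq a\leq m/2$. Choose such a partition uniformly at random. If $z$ fixes the partition but moves one of its parts, then $a\leq6$ and two of the letters moved by $z$ share a part. This has probability $O(1/m)$. If $z$ fixes every part, then each cycle of $z$ lies within a part. Since $z$ has a cycle of length at least $3$ or two cycles of length $2$, this has probability at most $((a-1)/(m-3))^2$. Thus $z$ fixes at most $(1/4+O(1/m))n$ points.
\end{proof}

\subsection{Proof of Theorem~\ref{third} for groups of diagonal type}

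\begin{proposition}\label{SD}
If $H$ is of diagonal type on $\Delta$, then $\mu(H)\geq2|\Delta|/5$.
\end{proposition}
\begin{proof}
It suffices to consider $1\neq g=(\varphi,\pi)\in\Aut(T)\times\Sym(r)$. If $\pi$ fixes a coordinate, then $g$ normalizes the product of the other $r-1$ factors of $T^r$. This subgroup is regular, so Lemma~\ref{regular} applies. We may therefore assume that $\pi$ has no fixed points, and hence has at most $r/2$ cycles.

The coset $D(t_1,\ldots,t_r)$ is fixed by $g$ if and only if there is $u\in T$ with $t_i^\varphi=ut_{i\pi}$ for all $i$. Such a tuple is determined by $u$ and one entry from each cycle of $\pi$, and each coset consists of $|T|$ tuples. So $g$ fixes at most $|T|^{r/2}$ points. For $r\geq3$ this is less than $|T|^{r-1}/2=|\Delta|/2$.

Let $r=2$. The fixed points are the cosets $D(1,t)$ with $t$ in $J=\{t\in T\mid t^\varphi=t^{-1}\}$. Suppose that $|J|>3|T|/5$ and pick $1\neq u\in J$. If $t$ and $ut$ both lie in $J$, then $t$ commutes with $u$. Hence $|\cent Tu|\geq2|J|-|T|>|T|/5$. This is impossible, as $T$ has no proper subgroup of index less than $5$.
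\end{proof}

\subsection{Proof of Theorem~\ref{third}: the end}

\begin{proof}[Proof of Theorem~\ref{third}]
By Lemma~\ref{regular}, $G$ has no regular normal subgroup. Let $H$, $\Delta$ and $\ell$ be as in Theorem~\ref{ONS}, and let $1\neq g=(h_1,\ldots,h_\ell)\pi\in G$.

If $\pi$ moves $i$, then coordinate $i\pi$ of a fixed point of $g$ is determined by coordinate $i$. So $g$ fixes at most $n/|\Delta|\leq n/2$ points. If $\pi=1$, then $g$ moves at least as large a proportion of points as each $h_i$ does. Therefore
\begin{equation}\label{product}
\mu(G)/n\geq\min\{1/2,\ \mu(H)/|\Delta|\}.
\end{equation}
It follows that $\mu(H)\leq|\Delta|/3$. By Proposition~\ref{SD}, $H$ is almost simple. By Proposition~\ref{AS}, either $H$ belongs to a finite list, or $H$ is a Cameron group and then so is $G$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\subsection{Minimal degree and element orders}

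The following lemma is due to Babai and Seress~\cite{BS}.

\begin{lemma}\label{orders}
A non-trivial permutation group $G$ of degree $n$ has $\meo(G)\leq n^{n/\mu(G)}$.
\end{lemma}
\begin{proof}
Let $g\in G$, and let $l(\omega)$ be the length of the cycle of $g$ through $\omega$. Let $p$ be a prime dividing $|g|$, and let $q$ be the $p$-part of $|g|$. Then $q$ divides $l(\omega)$ for every $\omega$ moved by $g^{|g|/p}$. Hence $|g|^{\mu(G)}\leq\prod_\omega l(\omega)\leq n^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,$(1)$ and $(2)$]
If $\mu(G)>n/3$, then we are done by Lemma~\ref{orders}. Otherwise $G\leq H\wr\Sym(\ell)$ as in Theorem~\ref{third}(2), with $|H|$ bounded. Part~(1) follows from~\eqref{product}. Also $\meo(G)\leq|H|\meo(\Sym(\ell))\leq|H|2^\ell\leq|H|n$, which is less than $n^3$ unless $n$ is bounded.
\end{proof}

\subsection{Alternating sections and invariant sets}

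We use the following consequence of~\cite[Theorem~5.2B]{DM}.

\begin{theorem}\label{smallindex}
There is a constant $k_0\geq7$ such that, if $k\geq k_0$ and $1\leq r\leq k/4$, then every subgroup of $\Sym(k)$ of index less than $\binom kr$ contains $\Alt(\Gamma)$ for some $\Gamma\subseteq\{1,\ldots,k\}$ with $|\Gamma|>k-r$.
\end{theorem}

The next lemma goes back to Wielandt~\cite{Wielandt} (see also~\cite{BabaiSRG}). We include a proof of the form that we need.

\begin{lemma}\label{thickness}
Let $G$ be a permutation group of degree $n$ with $\mu(G)\geq\theta n$, where $0<\theta\leq1$, and put $r=\lfloor\log_2n\rfloor+1$. If $\Alt(k)$ is a section of $G$, then $k\leq\max\{k_0,5r/\theta\}$.
\end{lemma}
\begin{proof}
Suppose not. Let $L\leq G$ be minimal subject to having an epimorphism $\phi:L\to\Alt(k)$. The kernel $N$ lies in every maximal subgroup of $L$, so it is nilpotent.

Let $\omega$ be a point. The index of $\phi(L_\omega)$ in $\Sym(k)$ is at most $2n<5^r\leq(k/r)^r\leq\binom kr$. By Theorem~\ref{smallindex}, $\phi(L_\omega)\geq\Alt(\Gamma_\omega)$ for some $\Gamma_\omega$ with $|\Gamma_\omega|>k-r>4r$. Let $M=\phi^{-1}(\Alt(\Gamma_\omega))$. Then $M=M_\omega N$, so $N$ is transitive on $\omega^M$.

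We claim that $M$ induces a soluble group $\overline M$ on any $M$-set $O$ of size less than $2^r$ on which $N$ is transitive. We use induction on $|O|$, and we may assume that $|O|>1$. Let $E$ be a minimal normal subgroup of $\overline M$ contained in the centre of $\overline N$. Then $E$ is elementary abelian and semiregular, so $|E|=p^e$ with $p$ prime and $e<r$.

Conjugation gives a homomorphism from the simple group $M/N\cong\Alt(\Gamma_\omega)$ to $\GL_e(p)$. Now $\Alt(\Gamma_\omega)$ contains elementary abelian subgroups of orders $2^r$ and $3^r$. One of these has order prime to $p$, and diagonalising over the algebraic closure shows that it does not embed in $\GL_e(p)$. So the homomorphism is trivial, and $E$ is central in $\overline M$. The kernel of $\overline M$ on the set of $E$-orbits centralizes a regular abelian group on each $E$-orbit, and is therefore abelian. The claim follows by applying induction to the set of $E$-orbits.

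For a $5$-subset $\Sigma$ of $\{1,\ldots,k\}$, let $K_\Sigma$ be the last term of the derived series of $\phi^{-1}(\Alt(\Sigma))$. This is a non-trivial perfect group. If $\Sigma\subseteq\Gamma_\omega$, then $K_\Sigma\leq M$, and so $K_\Sigma$ fixes $\omega$ by the claim. For each $\omega$, a random $\Sigma$ fails to lie in $\Gamma_\omega$ with probability at most $5r/k<\theta$. Hence some $K_\Sigma$ moves fewer than $\theta n$ points, a contradiction.
\end{proof}

\begin{lemma}\label{balanced}
Let $G\leq\Sym(\Omega)$ have degree $n\geq2$ and $\mu(G)\geq\theta n$, where $0<\theta\leq1$. Then there are $\Lambda,A\subseteq\Omega$ such that $|\Lambda|=O_\theta(\log n)$, $n/3\leq|A|\leq2n/3$, and $A$ is invariant under the pointwise stabilizer of $\Lambda$.
\end{lemma}
\begin{proof}
Choose points $\omega_1,\omega_2,\ldots$ as follows. As long as $G_{\omega_1,\ldots,\omega_i}$ has an orbit of size greater than $2n/3$, take $\omega_{i+1}$ in that orbit. These points are distinct, so the process stops with a set $\Lambda=\{\omega_1,\ldots,\omega_k\}$. All orbits of the pointwise stabilizer of $\Lambda$ have size at most $2n/3$. So some union $A$ of these orbits has size between $n/3$ and $2n/3$.

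To bound $k$, we may assume that it is large. The $G$-orbit of $(\omega_1,\ldots,\omega_k)$ in $\Omega^k$ has size greater than $(2n/3)^k$. The group $\Sym(k)$ acts on $\Omega^k$ by permuting coordinates, and it permutes the $G$-orbits. So the stabilizer $K$ of this orbit has index less than $(3/2)^k<\binom k{\lfloor k/4\rfloor}$ in $\Sym(k)$. By Theorem~\ref{smallindex}, $K$ contains $\Alt(j)$ for some $j>3k/4$. Every element of $K$ is induced on $\Lambda$ by an element of $G$, so $K$ is a section of $G$. Now apply Lemma~\ref{thickness}.
\end{proof}

\subsection{Base sizes of almost simple groups}

\begin{proposition}\label{baseAS}
If $G$ is an almost simple primitive group of degree $n$ on $\Omega$ and is not a Cameron group, then $b(G)=O((\log n)^2)$.
\end{proposition}
\begin{proof}
By Theorem~\ref{main}(1), Lemmas~\ref{thickness} and~\ref{balanced} apply with an absolute constant $\theta$. Let $T=\soc(G)$. If $T=\Alt(m)$, then $m=O(\log n)$ by Lemma~\ref{thickness}, and $b(G)\leq\log_2|G|=O((\log n)^2)$.

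Assume that $T$ is not alternating. By Theorem~\ref{epsilon}, $\eps(T)\geq\eps_0$ for an absolute constant $\eps_0>0$. Let $\Lambda$ and $A$ be as in Lemma~\ref{balanced}. Let $f\in\mathbb C^\Omega$ be the characteristic vector of $A$ minus the constant $|A|/n$. Then $\|f\|^2\geq2n/9$, and $f$ lies in the space of vectors with coordinate sum zero. Since $T$ is transitive, this space is an orthogonal direct sum of faithful irreducible $\mathbb CG$-modules.

Let $1\neq g\in G$. On a summand with character $\chi$, the operator $\E_{x\in G}\,xgx^{-1}$ is the scalar $\chi(g)/\chi(1)$. By Proposition~\ref{characters},
\[\E_{x\in G}|A^{xg}\mathbin\triangle A^x|=2\|f\|^2-2\,\mathrm{Re}\,\E_{x\in G}\langle fxgx^{-1},f\rangle\geq\frac{\eps_0}4\|f\|^2\geq\kappa n,\]
where $\kappa=\eps_0/18$. Say that a set \emph{separates} two points if it contains exactly one of them. Call two points \emph{far apart} if $A^x$ separates them for at least $\kappa|G|$ elements $x\in G$. The inequality shows that, for every $g\neq1$, there is a point $\omega$ far apart from $\omega^g$.

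Let $q=\lceil2\kappa^{-1}\log n\rceil$ and choose $x_1,\ldots,x_q\in G$ independently and uniformly at random. The probability that some two points which are far apart are separated by no $A^{x_i}$ is at most $\binom n2e^{-\kappa q}<1$. Fix a choice for which this does not happen.

Suppose that $g$ fixes $\Lambda^{x_1}\cup\cdots\cup\Lambda^{x_q}$ pointwise. Then $g$ leaves each $A^{x_i}$ invariant, so no $\omega$ is far apart from $\omega^g$, and hence $g=1$. Thus $b(G)\leq q|\Lambda|=O((\log n)^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}: the end}

\begin{proof}[Proof of Theorem~\ref{main}\,$(3)$]
Suppose first that $G$ has a regular normal subgroup $R$, and choose a generating set for $R$ of size at most $\log_2n$. A point together with its images under these generators is a base, so $b(G)\leq1+\log_2n$.

Otherwise let $H$, $\Delta$ and $\ell$ be as in Theorem~\ref{ONS}. We claim that $b(H)=O((\log|\Delta|)^2)$. If $H$ is almost simple, then it is not a Cameron group, and Proposition~\ref{baseAS} applies. If $H$ is of diagonal type, then $|\Delta|=|T|^{r-1}$ and $|H|\leq|\Delta|\,|\Aut(T)|\,r!$. As $T$ can be generated by at most $\log_2|T|$ elements, $|\Aut(T)|\leq|T|^{\log_2|T|}$. So $b(H)\leq\log_2|H|=O((\log|\Delta|)^2)$, and the claim is proved.

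Let $g=(h_1,\ldots,h_\ell)\pi\in G$ fix the constant tuples $(\delta,\ldots,\delta)$, for all $\delta$ in a base for $H$. Then every $h_i$ is trivial. Using two elements of $\Delta$ as binary digits, we can choose $\lceil\log_2\ell\rceil$ further tuples so that any two coordinates differ in one of them. If $g$ fixes these too, then $\pi=1$. Therefore
\[b(G)\leq b(H)+\lceil\log_2\ell\rceil=O((\log n)^2).\qedhere\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Babai81}L.~Babai, On the order of uniprimitive permutation groups, \textit{Ann. of Math.} \textbf{113} (1981), 553--568.

\bibitem{Babai82}L.~Babai, On the order of doubly transitive permutation groups, \textit{Invent. Math.} \textbf{65} (1982), 473--484.

\bibitem{BabaiSRG}L.~Babai, On the automorphism groups of strongly regular graphs I, in \textit{Proceedings of the 2014 Conference on Innovations in Theoretical Computer Science}, ACM, New York, 2014, 359--368.

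\bibitem{BS}L.~Babai, \'A.~Seress, On the degree of transitivity of permutation groups: a short proof, \textit{J. Combin. Theory Ser. A} \textbf{45} (1987), 310--315.

\bibitem{Bochert}A.~Bochert, \"Uber die Classe der transitiven Substitutionengruppen, \textit{Math. Ann.} \textbf{40} (1892), 176--193.

\bibitem{Cameron}P.~J.~Cameron, Finite permutation groups and finite simple groups, \textit{Bull. London Math. Soc.} \textbf{13} (1981), 1--22.

\bibitem{CR}C.~W.~Curtis, I.~Reiner, \textit{Representation theory of finite groups and associative algebras}, Interscience, New York, 1962.

\bibitem{DM}J.~D.~Dixon, B.~Mortimer, \textit{Permutation groups}, Springer-Verlag, New York, 1996.

\bibitem{Eberhard}S.~Eberhard, Hamming sandwiches, arXiv:2203.03687.

\bibitem{Gluck}D.~Gluck, Sharper character value estimates for groups of Lie type, \textit{J. Algebra} \textbf{174} (1995), 229--266.

\bibitem{GMPS}S.~Guest, J.~Morris, C.~E.~Praeger, P.~Spiga, On the maximum orders of elements of finite almost simple groups and primitive permutation groups, \textit{Trans. Amer. Math. Soc.} \textbf{367} (2015), 7665--7694.

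\bibitem{GS}S.~Guest, P.~Spiga, Finite primitive groups and regular orbits of group elements, \textit{Trans. Amer. Math. Soc.} \textbf{369} (2017), 997--1024.

\bibitem{Hall}J.~I.~Hall, Infinite alternating groups as finitary linear transformation groups, \textit{J. Algebra} \textbf{119} (1988), 337--359.

\bibitem{Jordan}C.~Jordan, Th\'eor\`emes sur les groupes primitifs, \textit{J. Math. Pures Appl.} \textbf{16} (1871), 383--408.

\bibitem{Kivva}B.~Kivva, On the automorphism groups of rank-4 primitive coherent configurations, arXiv:2110.13861.

\bibitem{LS}M.~W.~Liebeck, J.~Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces, \textit{Proc. London Math. Soc. (3)} \textbf{63} (1991), 266--314.

\bibitem{MS}M.~Malliaris, S.~Shelah, Regularity lemmas for stable graphs, \textit{Trans. Amer. Math. Soc.} \textbf{366} (2014), 1551--1585.

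\bibitem{Maroti}A.~Mar\'oti, On the orders of primitive groups, \textit{J. Algebra} \textbf{258} (2002), 631--640.

\bibitem{PS}C.~E.~Praeger, J.~Saxl, On the orders of primitive permutation groups, \textit{Bull. London Math. Soc.} \textbf{12} (1980), 303--307.

\bibitem{Pyber}L.~Pyber, On the orders of doubly transitive permutation groups, elementary estimates, \textit{J. Combin. Theory Ser. A} \textbf{62} (1993), 361--366.

\bibitem{SW}X.~Sun, J.~Wilmes, Structure and automorphisms of primitive coherent configurations, arXiv:1510.02195.

\bibitem{Wielandt}H.~Wielandt, Absch\"atzungen f\"ur den Grad einer Permutationsgruppe von vorgeschriebenem Transitivit\"atsgrad, \textit{Schriften Math. Sem. Inst. Angew. Math. Univ. Berlin} \textbf{2} (1934), 151--174.

\end{thebibliography}
\end{document}
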